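\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\gr}{\operatorname{gr}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Mmax}{\mathcal{M}_{\max}}

\title[Zero-entropy ground states]{Zero-entropy ground states of matrix products and of analytic expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
As the temperature tends to zero, the equilibrium states of a tuple of matrices accumulate on measures which maximise the top Lyapunov exponent. The finiteness conjecture of Lagarias and Wang, which is false, predicted that some maximising measure is periodic. We prove that for every finite tuple of invertible real matrices some maximising measure has zero entropy, and indeed that the measures of zero entropy are dense among the maximising measures. No irreducibility, domination, separation or genericity is assumed. The same holds for the singular value function, and for real-analytic cocycles over real-analytic expanding maps. In particular, over an analytic expanding map of any dimension, a measure of positive entropy is never the unique maximising measure of an analytic function.
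\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $M\geq 2$. We write $\Sigma_M:=\{1,\ldots,M\}^{\mathbb{Z}}$ for the full shift, $\sigma$ for the shift map, $\mathcal{M}_\sigma$ for the set of $\sigma$-invariant Borel probability measures with its weak-* topology, and $h(\mu)$ for the entropy of $\mu\in\mathcal{M}_\sigma$. If $f\colon\Sigma_M\to\mathbb{R}$ is H\"older continuous then the equilibrium state of $sf$ has positive entropy for every $s$, and as $s\to\infty$ these measures accumulate on measures which maximise $\int f\,d\mu$. For generic $f$ the maximising measure has zero entropy \cite{Mo08} and is even periodic \cite{Co16}. For individual $f$ nothing of the kind is true: if $K$ is a uniquely ergodic subshift of positive entropy \cite{HaKa67}, then the only maximising measure of $-\mathrm{dist}(\cdot,K)$ has positive entropy.

This article is concerned with the corresponding problem for matrices. For $x\in\Sigma_M$ and $a<b$ let $x_{[a,b)}$ denote the word $x_a\cdots x_{b-1}$. Given $\mathsf{A}=(A_1,\ldots,A_M)\in GL_d(\mathbb{R})^M$ and a word $w=w_1\cdots w_n$, put $A_w:=A_{w_n}\cdots A_{w_1}$. The top Lyapunov exponent is
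\[\Lambda(\mathsf{A},\mu):=\lim_{n\to\infty}\frac{1}{n}\int\log\|A_{x_{[0,n)}}\|\,d\mu(x),\]
and an \emph{equilibrium state} of $(\mathsf{A},s)$ is a measure which maximises $h(\mu)+s\Lambda(\mathsf{A},\mu)$. For $s>0$ these measures are by now well understood \cite{FeKa11,Mo18,BoMo18,Mo19,Mo21}. In particular I.~D. Morris \cite{Mo18} showed that for an irreducible tuple an equilibrium state can have zero entropy only in degenerate periodic cases, none of which is invertible.

Much less is known at $s=\infty$. The equilibrium states then accumulate on the measures which maximise $\Lambda(\mathsf{A},\cdot)$ (see \cite{Moh19}), and by \cite{Mo13} the maximum value is the logarithm of the joint spectral radius
\[\varrho_\infty(\mathsf{A}):=\lim_{n\to\infty}\max_{|w|=n}\|A_w\|^{1/n}.\]
J. Lagarias and Y. Wang \cite{LaWa95} conjectured that the maximum is always attained on a periodic orbit. T. Bousch and J. Mairesse \cite{BoMa02} disproved this with pairs of matrices whose maximising measure is Sturmian; an explicit pair is given in \cite{HMST11}. K. Hare, Morris and N. Sidorov \cite{HMS13} then showed that the optimal sequences can be forced to have polynomial complexity of arbitrarily high degree. In the other direction, J. Bochi and M. Rams \cite{BoRa16} proved that maximising measures have zero entropy for $2\times 2$ matrices which are dominated and satisfy a non-overlapping condition. These results suggest the following questions:
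\begin{itemize}
\item Can a tuple of matrices force every maximising measure to have positive entropy, as a H\"older function can?
\item When maximising measures of positive entropy exist, can they be isolated from those of zero entropy?
\item Are the answers special to matrices, or do they hold for all analytic potentials?
\end{itemize}
We answer the first two questions for all invertible matrices. We allow the products of norms studied in \cite{BoMo18}.

\begin{theorem}\label{th:matrix}
For $j=1,\ldots,k$ let $\mathsf{A}^{(j)}\in GL_{d_j}(\mathbb{R})^M$ and $\beta_j>0$. Let $\Mmax$ be the set of all $\mu\in\mathcal{M}_\sigma$ which maximise $\sum_{j}\beta_j\Lambda(\mathsf{A}^{(j)},\mu)$. Then:
\begin{enumerate}[(i)]
\item The measures of zero entropy form a dense $G_\delta$ subset of $\Mmax$.
\item Every ergodic element of $\Mmax$ is a limit of ergodic elements of $\Mmax$ which have zero entropy.
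\end{enumerate}
\end{theorem}

Complex matrices are included by regarding them as real matrices of twice the size. Taking exterior powers and powers of the determinant, we see that the theorem applies to every combination $\sum_i c_i\lambda_i$ of the Lyapunov exponents $\lambda_1\geq\cdots\geq\lambda_d$ of a single tuple with $c_1\geq\cdots\geq c_d$, and so to the singular value function. Zero entropy cannot be improved to periodicity, by \cite{BoMa02,HMST11}. Nor need all maximising measures have zero entropy, as any tuple of orthogonal matrices shows. For the norm of a single tuple we obtain the following.

\begin{corollary}\label{co:jsr}
Let $\mathsf{A}\in GL_d(\mathbb{R})^M$, and for each $s>0$ let $\mu_s$ be an equilibrium state of $(\mathsf{A},s)$. Then there is an ergodic measure $\mu$ with $h(\mu)=0$ and $\Lambda(\mathsf{A},\mu)=\log\varrho_\infty(\mathsf{A})$. If only finitely many ergodic measures maximise $\Lambda(\mathsf{A},\cdot)$, then all of them have zero entropy and $\lim_{s\to\infty}h(\mu_s)=0$.
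\end{corollary}
\begin{proof}
Everything except the last limit is immediate from Theorem \ref{th:matrix}(ii). Since $\Lambda(\mathsf{A},\mu_s)\geq\log\varrho_\infty(\mathsf{A})-s^{-1}\log M$ and $\Lambda(\mathsf{A},\cdot)$ is upper semicontinuous, every accumulation point of $\mu_s$ is maximising and so has zero entropy. Now use the upper semicontinuity of $h$.
\end{proof}

The third question has a history of its own. O. Jenkinson \cite{Je06} asked whether a measure of positive entropy can uniquely maximise a real-analytic function over the doubling map. R. Gao and W. Shen \cite{GaSh22} showed that it cannot: over an analytic expanding circle map, all maximising measures of an analytic function have zero entropy unless the function is cohomologous to a constant. That dichotomy fails in higher dimensions, as one sees by taking products. We show that the conclusion of Theorem \ref{th:matrix} holds nonetheless.

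\begin{theorem}\label{th:analytic}
Let $T$ be a real-analytic expanding map of a compact connected real-analytic manifold $Z$, and let $A\colon Z\to GL_d(\mathbb{R})$ be real-analytic. Then the conclusions of Theorem \ref{th:matrix} hold for the set of $T$-invariant probability measures which maximise the top Lyapunov exponent of the cocycle $A(T^{n-1}p)\cdots A(p)$.
\end{theorem}

The case $d=1$, $A=e^{\phi}$ shows that every real-analytic function $\phi$ has a maximising measure of zero entropy. When $Z$ is a torus we may also take $A=DT$.

The proof runs as follows. For a maximising measure $\mu$, the futures which can follow a given past are all exactly tied. We record the equations expressing these ties as a compact set, the \emph{state}, and show that words may be glued together along matching states without losing optimality. By analyticity the state is cut out by finitely many of the futures. Since $n$ symbols of the future share only $o(n)$ information with the past, it follows that the law of the state has dimension zero. The state therefore retains almost none of the randomness of the word just read, and we can reuse that randomness to choose the next word. This produces maximising measures of small entropy, and Baire's theorem finishes the argument.

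Several ingredients are adapted from earlier work. Section \ref{se:cal} is a version of the sub-action lemma of ergodic optimisation (see \cite{Je06}), combined with a special case of Ruelle's perturbation theorem \cite{Ru79}. Lemma \ref{le:led} is a form of Ledrappier's inequality between entropy and dimension \cite{Le84}. The idea that randomness which a process has forgotten can be used again comes from the derandomisation of space-bounded computation \cite{NiZu96}.

Both theorems are deduced from a single statement in \S\ref{se:sys}. Each of the three sections after that supplies one step of its proof, and we end with some open problems. By the \emph{past} of $x\in\Sigma_M$ we always mean $x_{<0}:=(x_i)_{i<0}$.

\section{Analytic matrix systems}\label{se:sys}

An \emph{analytic matrix system} consists of the following data:
\begin{itemize}
\item a connected real-analytic manifold $W$, possibly a single point, with a complete smooth Riemannian metric;
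\item analytic diffeomorphisms $F_1,\ldots,F_M$ of $W$ with $\|DF_i\|\leq\theta<1$;
\item for $j=1,\ldots,k$, analytic maps $A^{(j)}_1,\ldots,A^{(j)}_M\colon W\to GL_{d_j}(\mathbb{R})$ and a real number $\beta_j>0$.
\end{itemize}
For a word $w=w_1\cdots w_n$ put $F_w:=F_{w_n}\circ\cdots\circ F_{w_1}$ and
\[A_w^{(j)}(p):=A^{(j)}_{w_n}(F_{w_1\cdots w_{n-1}}p)\cdots A^{(j)}_{w_2}(F_{w_1}p)A^{(j)}_{w_1}(p).\]
Every sufficiently large closed ball with a given centre is mapped into its interior by each $F_i$, and we fix one such ball $B_0$. The limit $p(x):=\lim_{n\to\infty}F_{x_{[-n,0)}}(p)\in\inter B_0$ does not depend on $p\in W$. It is a continuous function of the past of $x$, and $p(\sigma x)=F_{x_0}p(x)$. We define
\[\Lambda(\mu):=\sum_{j=1}^k\beta_j\lim_{n\to\infty}\frac{1}{n}\int\log\bigl\|A^{(j)}_{x_{[0,n)}}(p(x))\bigr\|\,d\mu(x).\]
The function $\Lambda$ is affine and upper semicontinuous, and respects ergodic decompositions. Hence the set $\Mmax$ on which it is maximal is nonempty, compact and convex, and its extreme points are its ergodic elements.

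\begin{theorem}\label{th:main}
The conclusions of Theorem \ref{th:matrix} hold for every analytic matrix system.
\end{theorem}

Theorem \ref{th:matrix} is the case in which $W$ is a point.

\begin{proof}[Proof of Theorem \ref{th:analytic} assuming Theorem \ref{th:main}]
Give $Z$ a Riemannian metric which $T$ strictly expands, let $\pr\colon W\to Z$ be the universal cover, and lift $T$ to a diffeomorphism $\tilde T$ of $W$. Let $M$ be the number of preimages of a point. Choose deck transformations $\delta_1,\ldots,\delta_M$ representing the cosets of $T_*\pi_1(Z)$, and put $F_i:=\tilde T^{-1}\circ\delta_i$. These maps are contractions, and for each $p\in W$ the points $\pr F_ip$ are the preimages of $\pr p$. Put $k:=1$, $\beta_1:=1$, and let $A_i(p)$ be the transpose of $A(\pr F_ip)$.

The map $\pi(x):=\pr p(x)$ satisfies $T\circ\pi=\pi\circ\sigma^{-1}$. It is onto: if $B_0$ is large enough that $\pr B_0=Z$, then for every $n$ the sets $\pr F_wB_0$ with $|w|=n$ cover $Z$. Thus $\pi_*$ maps $\mathcal{M}_\sigma$ continuously onto the $T$-invariant measures, it does not increase entropy, and ergodic measures have ergodic lifts. The transpose of $A_{x_{[0,n)}}(p(x))$ is $A(T^{n-1}p')\cdots A(p')$ with $p'=\pi(\sigma^nx)$, so $\Lambda(\mu)$ is the top exponent of $\pi_*\mu$. Density in (i), and (ii), therefore pass from $\Sigma_M$ to $Z$. The $G_\delta$ property holds because entropy is upper semicontinuous for expanding maps.
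\end{proof}

The remaining sections use the following notation. Let $\Pi$ be the product of the projective spaces of $\mathbb{R}^{d_1},\ldots,\mathbb{R}^{d_k}$, and put $Y:=W\times\Pi$ and $B:=B_0\times\Pi$. For $y=(p,v_1,\ldots,v_k)\in Y$, with each $v_j$ represented by a unit vector, define
\[f_w(y):=\bigl(F_wp,A^{(1)}_w(p)v_1,\ldots,A^{(k)}_w(p)v_k\bigr),\qquad N_w(y):=\prod_{j=1}^k\bigl\|A_w^{(j)}(p)v_j\bigr\|^{\beta_j}.\]
Each $f_w$ is an analytic diffeomorphism of $Y$, and each $N_w$ is positive and analytic. We extend $f_w$ to $Y\times[0,\infty]$ by
\[g_w(y,t):=\bigl(f_wy,\;t/N_w(y)\bigr),\]
so that $g_w=g_{w_n}\circ\cdots\circ g_{w_1}$. Let $\mathcal{Q}$ be the class of finite products of positive real powers of non-negative analytic functions on $Y$, with the topology of locally uniform convergence. The maps $g_w$ permute the graphs $\gr q$ of the functions $q\in\mathcal{Q}$.

Finally, the function $\Phi(w):=\max_BN_w$ is submultiplicative, and for every $\mu\in\mathcal{M}_\sigma$
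\begin{equation}\label{eq:phi}
\lim_{n\to\infty}\frac1n\int\log\Phi(x_{[0,n)})\,d\mu(x)\leq\Lambda(\mu).
\end{equation}
Indeed, put $\phi_\ell(x):=\sum_j\beta_j\log\|A^{(j)}_{x_{[0,\ell)}}(p(x))\|$. For $p\in B_0$ the point $F_{x_{[0,i\ell)}}p$ is within $O(\theta^{i\ell})$ of $p(\sigma^{i\ell}x)$. Hence $\log\Phi(x_{[0,m\ell)})\leq\sum_{i<m}\phi_\ell(\sigma^{i\ell}x)+C_\ell$ with $C_\ell$ independent of $m$ and $x$. Integrate, and let $m$ and then $\ell$ tend to infinity.

\section{Recycling entropy}\label{se:rec}

We write $H$ for Shannon entropy and $I$ for mutual information. Let us call a Borel probability measure $\nu$ on a compact metric space $(\mathcal{S},d)$ \emph{zero-dimensional} if it has the following property. For every $\varepsilon>0$ and every sufficiently large integer $m$ there are random points $S,\hat S$ of $\mathcal{S}$ such that $S$ has law $\nu$, $\hat S$ takes finitely many values, and
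\begin{equation}\label{eq:zd}
\Pr\bigl(d(S,\hat S)>e^{-m}\bigr)<\varepsilon,\qquad I(S;\hat S)<\varepsilon m.
\end{equation}
Given maps $G_1,\ldots,G_M$ of $\mathcal{S}$ we write $G_w:=G_{w_1}\circ\cdots\circ G_{w_n}$.

\begin{proposition}\label{pr:rec}
Let $G_1,\ldots,G_M$ be Lipschitz maps of a compact metric space $\mathcal{S}$ into itself, and let $\mu\in\mathcal{M}_\sigma$ be ergodic. Let $S\colon\Sigma_M\to\mathcal{S}$ be a measurable function of the past which has zero-dimensional law and satisfies $S(x)=G_{x_0}S(\sigma x)$ almost everywhere. Then for each $n\geq1$ there is a stationary process $(a_i,S_i)_{i\in\mathbb{Z}}$ with values in $\{1,\ldots,M\}^n\times\mathcal{S}$ such that:
\begin{enumerate}[(i)]
\item $S_i=G_{a_i}S_{i+1}$ for all $i$;
\item $(a_0,S_0)$ has the same law as $(x_{[0,n)},S(x))$;
\item the entropy of the process $(a_i)$ is $o(n)$ as $n\to\infty$.
\end{enumerate}
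\end{proposition}

The proof relies on the fact that conditioning on a zero-dimensional state does not change entropy.

\begin{lemma}\label{le:led}
Let $(G_a)$ be a finite family of Lipschitz maps of a compact metric space $\mathcal{S}$, and let $(a_i,S_i)_{i\in\mathbb{Z}}$ be a stationary process with $S_i=G_{a_i}S_{i+1}$. If the law $\nu$ of $S_0$ is zero-dimensional, then the entropy of $(a_i)$ equals $H(a_{-1}\mid a_{\geq0},S_0)$.
\end{lemma}
\begin{proof}
The entropy equals $H(a_{-1}\mid a_{\geq0})$. Let $\mathcal{P}$ be a finite partition of $\mathcal{S}$ whose elements have $\nu$-null boundaries, and let $P_i$ be the element containing $S_i$. There are increasing sequences of such partitions with diameters tending to zero. By martingale convergence it therefore suffices to show that $J:=I(a_{-1};P_0\mid a_{\geq0})$ is zero.

Let $C\geq 1$ be an integer such that $e^C$ bounds the Lipschitz constants. Fix $\varepsilon<\frac14$, let $N$ be large, and put $m:=2CN$. Adjoin a random point $\hat S$ which is conditionally independent of the process given $S_0$ and is such that $(S_0,\hat S)$ satisfies \eqref{eq:zd}. For $0\leq i<N$ the point $G_{a_{-i}}\cdots G_{a_{-1}}\hat S$ is within $e^{-CN}$ of $S_{-i}$ with probability at least $1-\varepsilon$. If $N$ is large, the set of points lying within $e^{-CN}$ of an element of $\mathcal{P}$ other than their own has $\nu$-measure less than $\varepsilon$. So $P_{-i}$ can be guessed from $\hat S$ and $a_{\geq-i}$ with error probability at most $2\varepsilon$. By Fano's inequality
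\[H(P_{-i}\mid\hat S,a_{\geq-i})\leq\delta:=H(2\varepsilon,1-2\varepsilon)+2\varepsilon\log\#\mathcal{P}.\]
Using stationarity,
\[J=I(a_{-i-1};P_{-i}\mid a_{\geq-i})\leq I(a_{-i-1};\hat S\mid a_{\geq-i})+\delta.\]
Summing over $i$ yields
\[NJ\leq H(\hat S\mid a_{\geq0})-H(\hat S\mid a_{\geq-N})+N\delta\leq H(\hat S)-H(\hat S\mid S_0)+N\delta\leq(2C\varepsilon+\delta)N.\]
Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:rec}]
Let $\lambda^-_s$ and $\lambda^+_s$ be the conditional laws of $x_{[-n,0)}$ and $x_{[0,n)}$ given $S(x)=s$. Partition $[0,1)$, in lexicographic order, into half-open intervals $I^-_s(w)$ of lengths $\lambda^-_s(w)$, and likewise into intervals $I^+_s(w)$ of lengths $\lambda^+_s(w)$. Let $\lambda_s(w,w')$ be the length of $I^-_s(w)\cap I^+_s(w')$. This is a coupling of $\lambda^-_s$ and $\lambda_s^+$.

Consider the Markov chain which, from the point $(w',s)$, chooses $w$ with probability $\lambda_s(w,w')/\lambda^+_s(w')$ and moves to $(w,G_ws)$. Suppose that $(w',s)$ has the law of $(x_{[0,n)},S(x))$. Then $(w,s)$ has the law of $(x_{[-n,0)},S(x))$, so $(w,G_ws)$ has the law of $(x_{[-n,0)},S(\sigma^{-n}x))$. The initial law is therefore stationary. Let $(a_i,S_i)_{i\in\mathbb{Z}}$ be the stationary chain, indexed so that it runs in the direction of decreasing $i$. Then (i) and (ii) hold, and given $S_0=s$ the pair $(a_{-1},a_0)$ has law $\lambda_s$.

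Since $S$ is a function of the past,
\begin{equation}\label{eq:lower}
H(a_0\mid S_0)\geq H(x_{[0,n)}\mid x_{<0})=nh(\mu).
\end{equation}
We next bound the entropy of the pair. The left endpoint of $I^-_{S_0}(a_{-1})\cap I^+_{S_0}(a_0)$ is the left endpoint of one of the two intervals. Put $(b,c):=(0,a_{-1})$ if it is that of the first, and $(b,c):=(1,a_0)$ otherwise. Given $S_0$, the pair $(b,c)$ determines this endpoint, and hence determines $(a_{-1},a_0)$. Write $\mu[w]$ for the measure of the cylinder defined by $w$. Since $c$ is one of $a_{-1}$ and $a_0$, each of which has the law of $x_{[0,n)}$,
\[H(c)\leq\mathbb{E}\bigl(-\log\mu[c]\bigr)\leq nh(\mu)+2\int\bigl|\log\mu[x_{[0,n)}]+nh(\mu)\bigr|\,d\mu(x)=nh(\mu)+o(n)\]
by the Shannon--McMillan theorem. Thus $H(a_{-1},a_0\mid S_0)\leq nh(\mu)+o(n)$. By Lemma \ref{le:led} and \eqref{eq:lower}, the entropy of $(a_i)$ is at most
\[H(a_{-1}\mid a_0,S_0)=H(a_{-1},a_0\mid S_0)-H(a_0\mid S_0)=o(n).\qedhere\]
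\end{proof}

\section{Calibration of maximising measures}\label{se:cal}

Throughout this section we fix an analytic matrix system and an ergodic $\mu\in\Mmax$, and assume that
\begin{equation}\label{eq:standing}
\Lambda(\mu)=0\text{ and each of the $k$ cocycles has a simple top exponent for }\mu.
\end{equation}
The next result expresses the optimality of $\mu$ as an incidence between a point determined by the past and a graph determined by the future.

\begin{proposition}\label{pr:cal}
There exist measurable maps $x\mapsto z(x)\in\inter B\times(0,\infty)$ and $x\mapsto q_x\in\mathcal{Q}$, continuous functions $q^w\colon Y\to[0,\infty)$ indexed by words, and $\gamma>0$, such that for $\mu$-almost every $x$:
\begin{enumerate}[(i)]
\item $z(x)$ is a function of the past, and $z(\sigma x)=g_{x_0}z(x)$;
\item $z(x)\in\gr q_x$ and $\gr q_{\sigma x}=g_{x_0}(\gr q_x)$;
\item $\sup_E|q^{x_{[0,n)}}-q_x|=O(e^{-\gamma n})$ for every compact $E\subseteq Y$.
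\end{enumerate}
\end{proposition}

Implied constants in this section may depend on $x$ and on the compact set in question, but the exponential rates do not.

Let $u_j(x)$ be a unit vector spanning the top Oseledets line of the $j$th cocycle. This line is determined by the matrices $A^{(j)}_{x_i}(p(\sigma^ix))$ with $i<0$, so it is a function of the past. Put $a^{(j)}_n(x):=\|A^{(j)}_{x_{[0,n)}}(p(x))u_j(x)\|$. We treat covectors as row vectors.

\begin{lemma}\label{le:rank1}
There is $\gamma_1>0$ with the following property. For each $j$ and almost every $x$ there is an analytic map $\xi^{(j)}_x\colon W\to(\mathbb{R}^{d_j})^*$ such that $\xi^{(j)}_x(p(x))u_j(x)=1$ and, locally uniformly in $p$,
\[A^{(j)}_{x_{[0,n)}}(p)/a^{(j)}_n(x)=\pm u_j(\sigma^nx)\,\xi^{(j)}_x(p)+O(e^{-\gamma_1n}).\]
\end{lemma}
\begin{proof}
We drop the index $j$. For $i\leq n$ put $L_{i,n}:=(a_i/a_n)A_{x_{[i,n)}}(p(\sigma^ix))$, and let $u_n:=L_{0,n}u(x)=\pm u(\sigma^nx)$. Let $\eta_i$ be the covector which equals $1$ on $u_i$ and vanishes on the other Oseledets spaces at $\sigma^ix$. By Oseledets' theorem in its tempered form (see \cite[Chapter 4]{Ar98}) there are $\gamma_0>0$ and numbers $C_i=e^{o(i)}$ such that
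\begin{equation}\label{eq:osel}
\|\eta_i\|\leq C_i,\qquad\|L_{i,n}-u_n\eta_i\|\leq C_ie^{-\gamma_0(n-i)}.
\end{equation}
When $W$ is a point this already proves the lemma.

In general, take a large closed ball in $W$. The maps $F_i$ and $A_i$ extend holomorphically to a thin neighbourhood $\Omega$ of this ball in a complexification of $W$. If $\Omega$ is thin enough then each $F_i$ maps it into itself, and contracts a Hermitian extension of the metric by the factor $\theta_1:=(1+\theta)/2$. The matrices $P_n(p):=A_{x_{[0,n)}}(p)/a_n$ satisfy $P_{i+1}=(L_{i,i+1}+E_i)P_i$, where
\[E_i(p):=\frac{a_i}{a_{i+1}}\Bigl(A_{x_i}(F_{x_{[0,i)}}p)-A_{x_i}(F_{x_{[0,i)}}p(x))\Bigr)=O(\theta_1^i)\]
uniformly on $\Omega$. Hence
\[P_n=L_{0,n}+\sum_{i<n}L_{i+1,n}E_iP_i.\]
We have $\|L_{i,n}\|\leq2C_i$ and $\sum_iC_{i+1}\theta_1^i<\infty$, so Gronwall's inequality shows that $P_n$ is bounded on $\Omega$ uniformly in $n$. The series $\xi_x:=\eta_0+\sum_{i\geq0}\eta_{i+1}E_iP_i$ therefore converges exponentially fast on $\Omega$ to a holomorphic function, which equals $\eta_0$ at $p(x)$. Substituting \eqref{eq:osel} into the formula for $P_n$ shows that $P_n-u_n\xi_x$ is exponentially small.
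\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cal}]
Put $\omega(x):=(p(x),u_1(x),\ldots,u_k(x))\in\inter B$. This is a function of the past, and $\omega(\sigma x)=f_{x_0}\omega(x)$. Let $\psi(x):=\log N_{x_0}(\omega(x))$, and let $\psi_n(x)=\log N_{x_{[0,n)}}(\omega(x))$ be its Birkhoff sums. Then $\int\psi\,d\mu=\Lambda(\mu)=0$. Define
\[\kappa_x(p,v_1,\ldots,v_k):=\prod_{j=1}^k\bigl|\xi^{(j)}_x(p)v_j\bigr|^{\beta_j}.\]
We have $\kappa_x\in\mathcal{Q}$ and $\kappa_x(\omega(x))=1$. By Lemma \ref{le:rank1} there is $\gamma>0$ such that, locally uniformly on $Y$,
\begin{equation}\label{eq:kappa}
e^{-\psi_n(x)}N_{x_{[0,n)}}=\kappa_x+O(e^{-2\gamma n}).
\end{equation}
In particular $\kappa_x=e^{-\psi(x)}N_{x_0}\cdot(\kappa_{\sigma x}\circ f_{x_0})$.

We claim that for almost every $x$, whenever $n_i\to\infty$ and $\omega(\sigma^{n_i}x)\to y$,
\begin{equation}\label{eq:closing}
\limsup_{i\to\infty}e^{\psi_{n_i}(x)}\leq1/\kappa_x(y).
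\end{equation}
Write $y=(p,v_1,\ldots,v_k)$ and $w=x_{[0,n_i)}$, and let $p_w\in B_0$ be the fixed point of $F_w$. It lies within $O(\theta^{n_i})$ of $p(\sigma^{n_i}x)$, so $p_w\to p$. Let $\rho$ denote the spectral radius. By Lemma \ref{le:rank1} and the continuity of $\rho$,
\[\rho\bigl(A_w^{(j)}(p_w)\bigr)/a^{(j)}_{n_i}(x)\longrightarrow\bigl|\xi^{(j)}_x(p)v_j\bigr|.\]
On the other hand $\prod_j\rho(A_w^{(j)}(p_w))^{\beta_j}\leq1$, because $\Lambda\leq0$ on the periodic orbit defined by $w$. This proves \eqref{eq:closing}.

We next show that $\psi$ is a coboundary. Since $Y$ is second countable, there are a compact set $B'\subseteq Y$ and a set $\mathcal{C}$ of positive measure such that every $x\in\mathcal{C}$ satisfies $\omega(x)\in B'$ and $\kappa_x\geq\frac12$ on $B'$. Define
\[V(x):=\sup\{\psi_n(x)\colon n\geq0,\ \sigma^nx\in\mathcal{C}\}.\]
By \eqref{eq:closing} this is finite almost everywhere on $\mathcal{C}$, and hence almost everywhere by ergodicity. The function $V-V\circ\sigma-\psi$ is non-negative, and its Birkhoff averages tend to zero in probability. It therefore vanishes almost everywhere. Put
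\[\tau:=e^V,\qquad z(x):=(\omega(x),\tau(x)),\qquad q_x:=\tau(x)\kappa_x.\]
Then $\tau(\sigma x)=\tau(x)e^{-\psi(x)}$ and $q_x=N_{x_0}\cdot(q_{\sigma x}\circ f_{x_0})$. This gives (ii) and the second part of (i).

Let $\mathcal{U}$ be the support of the law of $z$ in $B\times(0,\infty)$. For almost every $x$ we have $z(x)\in\mathcal{U}$, and every $(y,t)\in\mathcal{U}$ is the limit of some sequence $z(\sigma^{n_i}x)$ with $n_i\to\infty$. Along such a sequence $e^{\psi_{n_i}(x)}\to\tau(x)/t$. So \eqref{eq:closing} gives
\begin{equation}\label{eq:support}
q_x(y)\leq t\quad\text{for all }(y,t)\in\mathcal{U},\quad\text{with equality at }z(x).
\end{equation}
It follows that $\tau(x)=\min\{t\colon(\omega(x),t)\in\mathcal{U}\}$ is a function of the past, which completes (i).

For (iii), put $q^w:=N_w/c_w$, where
\[c_w:=\sup\{N_w(y)/t\colon(y,t)\in\mathcal{U},\ t\geq1/|w|\}\]
and $c_w:=1$ if this set is empty. Let $w=x_{[0,n)}$ with $n\geq1/\tau(x)$. By \eqref{eq:kappa} and \eqref{eq:support} we have $e^{-\psi_n(x)}c_w=1/\tau(x)+O(ne^{-2\gamma n})$. Dividing \eqref{eq:kappa} by this gives (iii).
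\end{proof}

\section{A zero-dimensional space of states}\label{se:state}

We now construct the function $S$ to which Proposition \ref{pr:rec} will be applied. Identify $[0,\infty]$ with $[0,1]$ by $t\mapsto\bar t:=t/(1+t)$. The maps $g_i$ then become smooth diffeomorphisms of $Y\times[0,1]$. Put $X:=B\times[0,\infty]$ and $\partial X:=\partial B\times[0,\infty]$; the second set is empty when $W$ is a point. We give $Y\times[0,1]$ a product Riemannian metric $d$, scaled so that $X$ has diameter at most $1$.

Let $\mathcal{S}$ be the space of nonempty compact subsets of $X$ which contain $\partial X$, with the Hausdorff metric. It is compact. For $S\in\mathcal{S}$ define
\[G_iS:=(g_i^{-1}S\cap X)\cup\partial X,\qquad t(S):=\sup\{t\colon(y,t)\in S\setminus\partial X\},\]
where $\sup\emptyset:=0$. Each $G_i$ is Lipschitz, because $g_i^{-1}$ is Lipschitz on $X$ and any path from a point of $X$ to a point outside $X$ meets $\partial X$. Since $g_i$ maps $X$ into $X\setminus\partial X$, we have $g_w(G_wS\setminus\partial X)\subseteq S\setminus\partial X$, and therefore
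\begin{equation}\label{eq:glue}
t(G_wS)\leq\Phi(w)\,t(S).
\end{equation}

\begin{proposition}\label{pr:state}
Let $\mu\in\Mmax$ be ergodic and satisfy \eqref{eq:standing}. Then there is a measurable function of the past $S\colon\Sigma_M\to\mathcal{S}$, with zero-dimensional law, such that $S(x)=G_{x_0}S(\sigma x)$ and $0<t(S(x))<\infty$ almost everywhere.
\end{proposition}

Analyticity enters through the next lemma, which has no counterpart for H\"older functions. For $q\colon Y\to[0,\infty)$ and $z=(y,t)$ we write $D(q,z):=|\bar t-\overline{q(y)}|$. This quantity vanishes exactly on $\gr q$, and it is $1$-Lipschitz in the value $q(y)$.

\begin{lemma}\label{le:loj}
Let $q_1,q_2,\ldots\in\mathcal{Q}$, and suppose that $\Gamma:=\bigcap_i\gr q_i$ meets $X$. Then for all sufficiently large integers $L$,
\[d(z,\Gamma)^L\leq L\max_{i\leq L}D(q_i,z)\qquad\text{for all }z\in X.\]
\end{lemma}
\begin{proof}
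Call a set \emph{definable} if it is definable in the real field expanded by all restricted analytic functions and all real powers. This structure is o-minimal and polynomially bounded, and we use the following of its properties \cite{Mi94,DrMi96}.
\begin{enumerate}[(a)]
\item Every definable set is a finite union of definable connected analytic submanifolds. A definable subset of such a manifold with empty relative interior has smaller dimension.
\item If $\varphi$ is a continuous definable function on a compact definable set and $\varphi^{-1}(0)\neq\emptyset$, then $\mathrm{dist}(\cdot,\varphi^{-1}(0))^{r}\leq C|\varphi|$ for some $C,r>0$.
\end{enumerate}
(For the norm of a single tuple of matrices, these are the classical properties of semialgebraic sets.)

Cover $B$ by finitely many closed cubes lying in analytic charts, and let $E$ be one of them. The restriction to $E$ of each $q_i$ is definable. Put $Z_n:=\{y\in E\colon q_1(y)=\cdots=q_n(y)\}$. We claim that for every definable $U\subseteq E$ the sequence $U\cap Z_n$ is eventually constant, and we argue by induction on $\dim U$, starting from the empty set.

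By (a) we may assume that $U$ is a connected analytic submanifold on which either $q_1\equiv0$ or $q_1>0$. If every $q_i$ equals $q_1$ on $U$ there is nothing to prove. Otherwise choose $i$ for which this fails, and let $O$ be the interior in $U$ of the set where $q_i=q_1$. Then $O$ is also closed in $U$. When $q_1\equiv0$ this is because $\{q_i=0\}$ is the zero set of an analytic function. When $q_1>0$ it is because $q_1$ and $q_i$ are both positive, hence analytic, near each point of $U\cap\overline O$. So $O$ is empty, $U\cap Z_i$ has smaller dimension than $U$, and the claim follows.

Taking $U=E$, we find $n$ such that $\Gamma\cap(E\times[0,1])$ is the zero set of $\varphi:=\max_{i\leq n}D(q_i,\cdot)$ on $E\times[0,1]$. If this set is nonempty we apply (b), and if it is empty then $\varphi$ is bounded away from zero. In both cases $d(\cdot,\Gamma)^r\leq C\varphi$ on $E\times[0,1]$ for some $C,r>0$. There are finitely many cubes and $d(\cdot,\Gamma)\leq1$ on $X$, so the lemma follows.
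\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:state}]
Let $z(x)$, $q_x$, $q^w$ and $\gamma$ be given by Proposition \ref{pr:cal}, and let $\mu_x$ be the conditional measure of $\mu$ given the past of $x$. Define
\[\Gamma_0(x):=\{z\colon z\in\gr q_{x'}\text{ for }\mu_x\text{-almost every }x'\}.\]
Equivalently, $\Gamma_0(x)$ is the intersection of the graphs of all functions in the support of the law of $q_{x'}$ under $\mu_x$. It is a closed set depending measurably on the past. It contains $z(x)$, because $z(x')=z(x)$ for $\mu_x$-almost every $x'$.

The measure $\mu_{\sigma x}$ is obtained from $\mu_x$ by conditioning on $x'_0=x_0$ and shifting. So Proposition \ref{pr:cal}(ii) gives $g_{x_0}\Gamma_0(x)\subseteq\Gamma_0(\sigma x)$, and the intersection
\[\Gamma(x):=\bigcap_{n\geq0}g_{x_{[-n,0)}}\Gamma_0(\sigma^{-n}x)\]
is decreasing. Consequently $g_{x_0}\Gamma(x)=\Gamma(\sigma x)$. We put
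\[S(x):=(\Gamma(x)\cap X)\cup\partial X.\]
This is a function of the past and satisfies $S(x)=G_{x_0}S(\sigma x)$. We have $t(S(x))>0$ since $z(x)\in\Gamma(x)$. We have $t(S(x))<\infty$ since $\Gamma(x)$ lies in the graph of a continuous real function.

It remains to show that the law of $S$ is zero-dimensional. Let $x$ have law $\mu$. Given $x$, choose independent points $x^{n,i}$, for $n\geq0$ and $i\geq1$, where $x^{n,i}$ has law $\mu_{\sigma^{-n}x}$. Unconditionally each $x^{n,i}$ has law $\mu$. Define $q_{n,i}\in\mathcal{Q}$ by
\begin{equation}\label{eq:qni}
\gr q_{n,i}=g_{x_{[-n,0)}}\bigl(\gr q_{x^{n,i}}\bigr).
\end{equation}
Independent samples from a measure on a separable metric space almost surely form a dense subset of its support. Hence $\Gamma(x)=\bigcap_{n,i}\gr q_{n,i}$ almost surely. Given $\varepsilon>0$, Lemma \ref{le:loj} therefore provides a non-random integer $L$ such that, with probability greater than $1-\varepsilon/2$,
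\begin{equation}\label{eq:good}
d(z,\Gamma(x))^L\leq L\max_{n,i\leq L}D(q_{n,i},z)\qquad\text{for all }z\in X.
\end{equation}

Let $m$ be large and put $\ell:=\lceil4Lm/\gamma\rceil$ and $\delta:=e^{-2Lm}$. Consider the finite-valued random variable
\[R:=\Bigl(x_{[-L,0)},\ \bigl(x^{n,i}_{[0,\ell)}\bigr)_{n,i\leq L}\Bigr).\]
Define $\hat q_{n,i}$ as in \eqref{eq:qni}, but with $q_{x^{n,i}}$ replaced by $q^w$ for $w=x^{n,i}_{[0,\ell)}$. For $n,i\leq L$ these functions are determined by $R$. We apply Proposition \ref{pr:cal}(iii) to the compact set $\bigcup_{|w|\leq L}f_w^{-1}B$. Since $e^{-\gamma\ell}\leq\delta^2$, for large $m$ we have with probability greater than $1-\varepsilon/2$
\begin{equation}\label{eq:good2}
\sup_B|\hat q_{n,i}-q_{n,i}|\leq\delta\qquad\text{for all }n,i\leq L.
\end{equation}
Now put
\[\hat S:=\Bigl\{z\in X\colon\max_{n,i\leq L}D(\hat q_{n,i},z)\leq\delta\Bigr\}\cup\partial X,\]
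or $\hat S:=X$ if this set is empty. Suppose that \eqref{eq:good} and \eqref{eq:good2} both hold. Then $S(x)\subseteq\hat S$. Moreover every point of $\hat S\setminus\partial X$ is within $(2L\delta)^{1/L}\leq e^{-m}$ of $\Gamma(x)$, and hence of $S(x)$. This is the first condition in \eqref{eq:zd}.

For the second, note that the $L(L+1)$ words $x^{n,i}_{[0,\ell)}$ appearing in $R$ are independent given $x_{<0}$. Each has entropy $H(x_{[0,\ell)})$ and conditional entropy $\ell h(\mu)$. Therefore
\[I(S;\hat S)\leq I(x_{<0};R)\leq L\log M+L(L+1)\bigl(H(x_{[0,\ell)})-\ell h(\mu)\bigr).\]
Since $L$ is fixed and $\ell=O(m)$, the right-hand side is $o(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\mu\in\Mmax$ be ergodic. We first show that $\mu$ is a limit of measures $\mu_n\in\Mmax$ with $h(\mu_n)\to0$.

Let $r_j$ be the multiplicity of the top exponent of the $j$th cocycle with respect to $\mu$. Replace that cocycle by its $r_j$th exterior power and $\beta_j$ by $\beta_j/r_j$. This leaves $\Lambda(\mu)$ unchanged and does not increase $\Lambda$ anywhere. So $\mu$ is maximising for the new system, and every maximising measure of the new system is maximising for the old one. After multiplying the first cocycle by a constant, we may therefore assume \eqref{eq:standing}.

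Let $S$ be given by Proposition \ref{pr:state}. For each $n$ let $(a_i,S_i)$ be the process given by Proposition \ref{pr:rec}. Let $\mu_n'$ be the law of the sequence $\cdots a_{-1}a_0a_1\cdots$, in which $a_0$ occupies the positions $0,\ldots,n-1$, and put
\[\mu_n:=\frac1n\sum_{i=0}^{n-1}\sigma^i_*\mu_n'\in\mathcal{M}_\sigma.\]
By Proposition \ref{pr:rec}(ii) we have $|\mu_n[w]-\mu[w]|\leq|w|/n$ for every word $w$, so $\mu_n\to\mu$. By Proposition \ref{pr:rec}(iii) we have $h(\mu_n)\to0$. By Proposition \ref{pr:rec}(i) and \eqref{eq:glue},
\[\frac1m\log\Phi(a_0\cdots a_{m-1})\geq\frac1m\bigl(\log t(S_0)-\log t(S_m)\bigr),\]
and by stationarity the right-hand side tends to zero in probability as $m\to\infty$. The limit $\lim_m\frac1m\log\Phi(x_{[0,m)})$ exists $\mu_n$-almost everywhere and is $\sigma$-invariant, by the subadditive ergodic theorem. It is thus non-negative almost everywhere for $\mu_n'$, and so also for $\mu_n$. Now \eqref{eq:phi} gives $\Lambda(\mu_n)\geq0$, that is, $\mu_n\in\Mmax$.

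We return to the original system. For $\varepsilon>0$ the set $\{\nu\in\Mmax\colon h(\nu)<\varepsilon\}$ is convex and relatively open, because entropy is affine and upper semicontinuous. We have just shown that its closure contains every extreme point of $\Mmax$. By the Krein--Milman theorem it is dense, and (i) follows from Baire's theorem.

Almost every ergodic component of a maximising measure of zero entropy is again maximising and of zero entropy. By (i), $\Mmax$ is therefore the closed convex hull of the set of its ergodic elements of zero entropy. By Milman's converse to the Krein--Milman theorem, the closure of that set contains every extreme point of $\Mmax$. This proves (ii).
\end{proof}

\section{Directions for future research}

\subsection{Singular matrices}
Invertibility is essential to our proof, since it is what makes the maps $G_i$ Lipschitz. For singular matrices some Lyapunov exponents may be $-\infty$, and a zero-dimensional state might then still remember the whole of the past. We have not been able to exclude this possibility, but we do not expect it to matter.
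\begin{conjecture}
Theorem \ref{th:matrix} holds without the assumption of invertibility.
\end{conjecture}

\subsection{Complexity of optimal sequences}
Our results concern measure-theoretic entropy. They do not show that some maximising measure is supported on a subshift of zero topological entropy, and Baire's theorem gives no bound on subword complexity. It would be interesting to know whether the polynomial growth found in \cite{HMS13} is the worst that can be forced.

\subsection{Invertible dynamics}
For an analytic Anosov diffeomorphism the stable and unstable holonomies are in general not analytic, and we have no substitute for the class $\mathcal{Q}$. We do not know whether Theorem \ref{th:analytic} holds in that setting, even for scalar potentials over linear automorphisms of the torus.

\end{document}
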